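# Generators and relations for SL₂ conformal blocks on every smooth curve

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $C$ be a smooth connected complex projective curve of genus $g\ge2$, with canonical bundle $K$ and distinct marked points $p=(p_1,\dots,p_n)$. Let $V(r,k)$ be the space of sections of the line bundle of weights $r=(r_1,\dots,r_n)$ and level $k$ on the stack $\mathcal M_{C,p}$ of quasi-parabolic $SL_2$-bundles. Put
$$\operatorname{Cox}(C,p)=\bigoplus_{r,k}V(r,k),\qquad R(r,k)=\bigoplus_{N\ge0}V(Nr,Nk).$$
For $n=0$ the Cox ring is $\bigoplus_kH^0(SU_C(2),\mathcal L^k)$, where $\mathcal L$ is the determinant bundle.

**Previous results.** The best results I know of are the following.

* For *generic* $(C,p)$, Manon [M1, Theorem 1.11] proved that $R(r,2\ell)$ is generated in degree one with relations of degree at most 3, when $\ell\ge2$ and $\sum r_j$ is even. He also proved that $R(2r,2\ell)$ is Koszul.
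* For *generic* $(C,p)$, the Cox ring is generated in levels at most 2, with relations in levels at most 4 [M2, Theorem 1.5].
* For *generic* $C$, Abe [Ab] proved that $\mathcal L$ embeds $SU_C(2)$ as a projectively normal variety.
* The map $\operatorname{Sym}^2H^0(\mathcal L)\to H^0(\mathcal L^2)$ is bijective if $C$ has no vanishing thetanull, and is not surjective otherwise (Beauville [B1]). In the first case the corresponding map in degree 4 is surjective (van Geemen–Previato [GP]). Surjectivity in all degrees is discussed as an open problem in [B2, §4].

The first three results are proved by degenerating $C$, so they do not apply to any specified smooth curve. We remove the genericity assumption on $C$.

Call an effective divisor $T$ **exceptional** if some square root of $K(-T)$ has a nonzero section.

**Theorem A.** *For every $(C,p)$, the ring $\operatorname{Cox}(C,p)$ is generated in levels 1 and 2. Generators in $V(r,2)$ are needed only if $\sum_{r_j=1}p_j$ is exceptional.*

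**Theorem B.** *For every $(C,p)$ with $n\le1$, the relations of $\operatorname{Cox}(C,p)$ are generated in levels at most 4. Consequently:*

1. *The ring $\bigoplus_k H^0(SU_C(2),\mathcal L^k)$ is generated in degree one if and only if $C$ has no vanishing thetanull. In that case the ideal of $SU_C(2)\subset\mathbb P^{2^g-1}$ is generated by cubics and quartics.*
2. *For every $C$, the bundle $\mathcal L^2$ embeds $SU_C(2)$ as a projectively normal variety whose ideal is generated by quadrics.*

**Theorem C.** *For every $C$ and every $\Lambda$ of odd degree, the section ring of the ample generator of $\operatorname{Pic}SU_C(2,\Lambda)$ is Koszul. This is the ring $R(2,2)$ for $n=1$.*

**Theorem D.** *Let $C$ be any curve as above, and fix $r$ and $\ell\ge1$. The following hold for all $p$ in a dense open subset of $C^n$, and for all $p$ if $n\le1$.*

1. *If $\ell\ge2$ and $\sum r_j$ is even, then $R(r,2\ell)$ is generated in degree one with relations of degree at most 3.*
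2. *The ring $R(2r,2\ell)$ is generated in degree one with quadratic relations.*

The bounds 2 and 4 are sharp, by Beauville's result and by the Coble quartic in genus 3. Theorem D extends the generation and relation statements of Manon's theorem to every smooth curve. I extend his Koszul statement only in the case of Theorem C, and I do not prove Theorem D for all $p$ when $n\ge2$.

**Method.** We filter the diagonal of the stack of bundles. This filters bar complexes by cohomology groups on products of symmetric powers of $C$. These groups are controlled by square roots of $K(-T)$, and the residue theorem bounds the locus where such roots have sections.

The filtration is a global analogue of the Peter–Weyl theorem for current groups [FKM]. The resulting expansion is modelled on the fermionic formulas of [FS], and Lemma 4 on the free fermion of the Goddard–Kent–Olive coset construction. The tensor bundles of §4 are used to study derived categories in [TT] and [XY].

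## 2. Conventions and quoted facts

Operations on complexes are derived. We write $D^{\le a}$ for the complexes with no cohomology above degree $a$. We also use $R\Gamma(\mathcal X,-)$ for the direct image along $\mathcal X\times S\to S$. Constant one-dimensional tensor factors are ignored.

Let $\mathcal B_\Lambda$ be the stack of rank two bundles $E$ with an isomorphism $\det E\cong\Lambda$. Put $\lambda(F)=\det R\Gamma(C,F)$ and $\mathcal L=\mathcal L(E)=\lambda(E)^{-1}$.

The stack $\mathcal M_{C,p}$ parametrizes $E\in\mathcal B_{\mathcal O}$ with quotient lines $E_{p_j}\to Q_j$. The space $V(r,k)$ consists of the sections of $\mathcal L(r,k)=\mathcal L^k\otimes\bigotimes Q_j^{r_j}$. It vanishes unless $0\le r_j\le k$ and $\sum r_j$ is even.

**(F1) Vanishing** [Te]. If $0\le r_j\le k$ for all $j$, then $\mathcal L(r,k)$ has no higher cohomology.

**(F2) Weights** [TW, §1]. Let $d\ge0$ be the slope of the first Harder–Narasimhan piece of $E$ minus the slope of $E$. The associated rational cocharacter acts on $\operatorname{gr}E$ with weights $\pm d$. It acts on $\mathcal L$ with weight $-2d^2$, and on the determinant of the normal bundle $\nu$ of the stratum with weight $-2d(2d+g-1)$.

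If all weights of $\mathcal F\otimes\det\nu$ are negative, then the perfect complex $\mathcal F$ has no local cohomology along that stratum. The same holds on $\mathcal B_\Lambda\times\mathcal B_\Lambda$, where the weights of the two factors add.

Call a perfect complex on $\mathcal B_\Lambda$ **tame** if its weights are bounded above by a linear function of $d$. By the argument of [TW, §1], its cohomology is computed on a quasi-compact open substack and is coherent in families. Hence base change and the Künneth formula apply to it.

## 3. Exceptional divisors

**Lemma 1.** *Fix an effective divisor $T_0$. The closed set of $(y_1,\dots,y_N)\in C^N$ for which $T_0+\sum y_t$ is exceptional has dimension at most $N/2$.*

*Proof.* Let $S$ be a smooth irreducible variety, étale over a component of this set, carrying a family of nonzero holomorphic one-forms $\omega_s$ with
$$\operatorname{div}\omega_s=T_0+\sum y_t+2D_s,\qquad D_s\ge0.$$
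We may assume that the zeros of $\omega_s$ are disjoint sections with constant multiplicities.

We repeatedly find a group of coordinates $y_t$ that depends on at most half as many parameters as it has members. We then replace $S$ by a general fibre on which that group is constant. Once all coordinates are used, this gives $\dim S\le N/2$.

The first group consists of the coordinates that coincide with another coordinate or with a point of $T_0$. After these are fixed, the remaining $y_t$ are distinct zeros of odd order, and all other zeros of odd order are constant.

Let $2a+1$ be the least order among the remaining $y_t$, and let $I$ index those of this order. Along an arc in $S$ with parameter $s$, consider
$$\big(\partial_s^{a+1}\sqrt{\omega_s}\big)^2\big|_{s=0}.$$
This is a single-valued meromorphic one-form on $C$. It is regular at the zeros of even order, at the constant zeros, and at the zeros of order at least $2a+3$. Near $y_t$, for $t\in I$, write $\sqrt{\omega_s}=u(z,s)(z-y_t(s))^{a+1/2}\sqrt{dz}$ with $u$ a unit. The residue at $y_t$ is then $c_t\dot y_t^{\,2a+2}$, where $c_t\ne0$ depends only on the base point of the arc and the local coordinate.

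By the residue theorem, $\sum_{t\in I}c_tv_t^{2a+2}$ vanishes on the image $U\subset\mathbb C^I$ of the tangent space of $S$. Differentiating, we see that the finite map $v\mapsto(c_tv_t^{2a+1})_t$ sends $U$ into $U^\perp$. Thus $\dim U\le|I|/2$. Fix this group and repeat. ∎

## 4. Level one

Let $C_m=\operatorname{Sym}^mC$, with quotient map $\pi:C^m\to C_m$. For a vector bundle $F$ on $C$, let $W_m(F)$ and $A_m(F)$ be the invariant and the sign summands of $\pi_*F^{\boxtimes m}$. These are vector bundles whose fibre at a reduced divisor $D$ is $\bigotimes_{x\in D}F_x$. We write $A(F)_D$ for the fibre of $A_{\deg D}(F)$ at any $D$.

With $D$ the universal divisor, put $\delta=A_m(\mathcal O)^{-1}=\lambda(\mathcal O(-D))$. For a line bundle $\zeta$, the bundle $W_m(\zeta)$ is the Deligne pairing $\langle\zeta,D\rangle$. The projection formula, duality for $\pi$, and the Künneth formula give
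$$A_m(F\otimes\zeta)=A_m(F)\otimes W_m(\zeta),\quad W_m(F)^\vee=A_m(F^\vee)\otimes\delta,\quad R\Gamma(A_m(\zeta))=\textstyle\bigwedge^mR\Gamma(\zeta).\tag{1}$$

**Lemma 2.** *Let $F$ have rank two. Let $F'\subset F$ be the universal modification at $x$, parametrized by $\mathbb P=\mathbb P(F_x)$, with quotient $Q=\mathcal O(1)$. Then, naturally in families of $(F,x)$:*

*(a) the inclusion $F(-x)\subset F'$ induces $A_m(F(-x))\cong R\Gamma(\mathbb P,A_m(F'))$;*

*(b) $A_m(F)|_{x+C_{m-1}}\cong R\Gamma(\mathbb P,A_{m-1}(F')\otimes Q)$.*

*Proof.* Let $M_0\subset M'\subset M$ be the sections of $F(-x)\subset F'\subset F$ on an affine open set $U\ni x$. The sections of $A_m(F)$ on $\operatorname{Sym}^mU$ are $\bigwedge^mM$. On $\mathbb P$ there is an exact sequence
$$0\to\textstyle\bigwedge^mM_0\otimes\mathcal O\to\bigwedge^mM'\to\bigwedge^{m-1}M_0\otimes\mathcal O(-1)\to0.$$
This proves (a), and the vanishing of $H^1$ in (b).

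Contraction with $M\to Q$ gives a map $\bigwedge^mM/\bigwedge^mM_0\to H^0(\bigwedge^{m-1}M'\otimes Q)$, linear over the symmetric functions. It is an isomorphism on the two graded pieces $\bigwedge^{m-1}M_0\otimes F_x$ and $\bigwedge^{m-2}M_0\otimes\det F_x$. Its source is the module of sections of $A_m(F)|_{x+C_{m-1}}$. This proves (b). ∎

Put $\mathbb V_\Lambda(D)=R\Gamma(\mathcal B_{\Lambda(-D)},\mathcal L)$. If $\deg\Lambda(-D)$ is odd, this is zero, because the automorphism $-1$ acts on $\mathcal L$ by $-1$. Otherwise it is a vector bundle in degree zero as $D$ varies, by (F1).

**Lemma 3.** *On $C_m\times C_{m'}$ we have $R\Gamma(\mathcal B_\Lambda,\mathcal L\otimes A(E)_D\otimes A(E)_{D'})\cong\mathbb V_\Lambda(D+D')$.*

*Proof.* Pull back to $C^m\times C^{m'}$ and write $D'=x+D''$. By Lemma 2(b) and the identity $\mathcal L(E)\otimes Q=\mathcal L(E')$, the left side is the cohomology of
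$$\mathcal L(E')\otimes A(E)_D\otimes A(E')_{D''}$$
on the stack of modifications $E'\subset E$ at $x$. Push forward to the stack of bundles $E'$. Lemma 2(a), with $F=E'(x)$, replaces $A(E)_D$ by $A(E')_D$.

We have thus removed $x$ from $D'$ and replaced $\Lambda$ by $\Lambda(-x)$. Removing all points of $D'$ and $D$ gives the isomorphism on $C^m\times C^{m'}$.

Where the points are distinct, it identifies both sides with the sections of $\mathcal L(E')$ on the stack of modifications along $D+D'$. This identification is equivariant, since permutations act on $\det(E/E')=\bigotimes Q_x$ with the sign used to define $A_m$. So the isomorphism descends. ∎

**Lemma 4.** *Fix $\Lambda,D',D''$. The vector bundle*
$$\mathcal G=\mathbb V_\Lambda(D'+D)^\vee\otimes\mathbb V_\Lambda(D''+D)^\vee\otimes W_m(\Lambda)\otimes\delta^{-2}\qquad(D\in C_m)$$
*is a direct summand of a finite direct sum of line bundles $A_m(\zeta)$ with $\zeta^2\cong K(D'+D'')$.*

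*Proof.* Assume $\mathcal G\ne0$, and write line bundles additively. Choose $\beta$ and $\zeta$ with $2\beta=D'-D''$ and $2\zeta=K+D'+D''$. Let $\rho:X\to C_m$ be the stack of square roots $\xi$ of $\Lambda-D'-D$. Then $\xi+\beta$ is a square root of $\Lambda-D''-D$.

If $\det E$ is trivial, then $\lambda(E\otimes\xi)=\lambda(E)+2\lambda(\xi)$. Hence $\rho^*\mathcal G$ is a sum of copies of the line bundle
$$G=2\lambda(\xi)+2\lambda(\xi+\beta)+\langle\Lambda,D\rangle-2\delta.$$
Use the standard identities $\lambda(a+b)=\lambda(a)+\lambda(b)+\langle a,b\rangle$ and $2\lambda(a)=\langle a,a-K\rangle$. Modulo constant lines they give
$$2\lambda(\xi)+2\lambda(\xi+\beta)=\langle\xi,2\xi+2\beta-2K\rangle,\qquad \langle\Lambda,D\rangle=\langle\xi,-2\Lambda\rangle,$$
$$\delta=\lambda(2\xi+D'-\Lambda)=\langle\xi,2\xi-K+2D'-2\Lambda\rangle.$$
Therefore $G+\delta=-\langle\xi,K+D'+D''\rangle=\langle\zeta,D\rangle$, that is, $G=\rho^*A_m(\zeta)$.

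The stack $X$ is a $\mu_2$-gerbe over the pullback of the doubling map of the Picard variety. So $\rho_*\mathcal O=\bigoplus_{2\epsilon=0}W_m(\epsilon)$. Thus $\mathcal G$ is a summand of $\rho_*\rho^*\mathcal G$, which is a sum of bundles $A_m(\zeta+\epsilon)$. ∎

## 5. The diagonal

Let $\mathcal K=\Delta_*\mathcal O$ on $\mathcal B_\Lambda\times\mathcal B_\Lambda$. Write $(E,E')$ for a point of this stack, and put $H=E\otimes E'^\vee$.

**Proposition 5.** *The complex $\mathcal K$ is the colimit of perfect complexes $\mathcal O=F_0\to F_1\to\cdots$, with successive cones*
$$\mathcal K_m=R\Gamma\big(C_m,W_m(E)\otimes W_m(E'^\vee)\big)^\vee.$$
*For reduced $D\in C_m$, products of matrix coefficients at the points of $D$ define a map $\bigotimes_{x\in D}H_x^\vee\to F_m$. Its projection to $\mathcal K_m$ is dual to evaluation at $D$.*

*Proof.* The derived fibre of $\Delta$ is the derived space of sections $\varphi$ of $H$ with $\det\varphi=1$. Formation of derived section spaces commutes with fibre products. So, with $M=R\Gamma(C,H)^\vee$ and $N=R\Gamma(C,\mathcal O)^\vee$,
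$$\mathcal K=\operatorname{Sym}M\otimes_{\operatorname{Sym}N}\mathcal O.$$
Here $N\to\operatorname{Sym}^2M$ is induced by $\det$, and $N\to\mathcal O$ is evaluation at $1$.

Filter the Koszul model $\operatorname{Sym}(M\oplus N[1])$ by giving $M$ degree 1 and $N$ degree 2. Passing to the associated graded replaces the equation $\det\varphi=1$ by $\det\varphi=0$. The dual of the degree $m$ piece is the total complex with terms
$$\operatorname{Sym}^{m-2j}R\Gamma(H)\otimes\textstyle\bigwedge^jR\Gamma(\mathcal O),\qquad j\ge0,$$
and differential given by contraction with $\det$. Here we use a model of $R\Gamma$ with strictly commutative products, such as the Thom–Sullivan model.

By the Künneth formula this total complex is $R\Gamma(C_m,\mathcal E^\bullet)$, where $\mathcal E^j$ is the direct image of $W_{m-2j}(H)\boxtimes A_j(\mathcal O)$ under $(D,D')\mapsto D+2D'$. It remains to prove exactness of
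$$0\to W_m(E)\otimes W_m(E'^\vee)\to\mathcal E^0\to\mathcal E^1\to\cdots.\tag{2}$$
The first map is multiplication. It is injective because it is generically an isomorphism of vector bundles. Its image is killed by the next map, because a symmetric section restricted to a diagonal takes values in $\operatorname{Sym}^2E$ in the two factors concerned.

Exactness can be checked after completion. So we may replace $C$ by $\mathbb A^1$, with coordinate $z$, and take trivial bundles. Summed over $m$, the graded dual of $\mathcal E^\bullet$ is the Koszul complex on the coefficients of $a(z)e(z)-b(z)c(z)$ in the ring $\mathbb C[a_i,b_i,c_i,e_i:i\ge0]$.

Give $a_i$ and $e_i$ weight $i^2$, give $b_i$ weight $(i+\frac12)^2$, and give $c_i$ weight $(i-\frac12)^2$. The lowest terms of the coefficients of $z^{2i}$ and $z^{2i+1}$ are $a_ie_i$ and $-b_ic_{i+1}$. These are pairwise coprime, so the coefficients form a regular sequence. Hence $\mathcal E^\bullet$ has only $H^0$. Its Hilbert series, with $s$ recording $m$ and $u$ the degree in $z$, is the left side of
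$$\prod_{i\ge0}\frac{1-s^2u^i}{(1-su^i)^4}=\sum_{m\ge0}\frac{h_m^2\,s^m}{(u)_m},\qquad (u)_m=\prod_{i=1}^m(1-u^i),\quad h_m=\sum_{j=0}^m\frac{(u)_m}{(u)_j(u)_{m-j}}.$$
This identity is the classical Mehler formula for Rogers–Szegő polynomials, with both arguments equal to 1; see [An, Chapter 3, Examples].

The module $W_m(\mathcal O^2)$ is free over the symmetric polynomials and has Hilbert series $h_m/(u)_m$. So the right side is the Hilbert series of the first term of (2). This proves exactness. The statement about matrix coefficients follows from the construction. ∎

The stack is not quasi-compact, so we need a convergence statement.

**Lemma 6.** *If $\mathcal F,\mathcal F'$ are tame, then $R\Gamma((\mathcal F\boxtimes\mathcal F')\otimes\mathcal K)=\operatorname{colim}_mR\Gamma((\mathcal F\boxtimes\mathcal F')\otimes F_m)$.*

*Proof.* At a split point of the stratum $(d,d')$, the bundle $H$ is a sum of semistable bundles whose slopes equal their weights $\pm d\pm d'$. The fibre of $F_m$ is built from summands of $\operatorname{Sym}H^0(H)^\vee\otimes\bigwedge H^1(H)^\vee$.

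The first factor has no positive weights. By Riemann–Roch, the weights of the second are at most
$$\sum_{w=d+d',\,|d-d'|}w(w+g-1)=2d^2+2d'^2+O(d+d').$$
So the weights of $(\mathcal F\boxtimes\mathcal F')\otimes F_m\otimes\det\nu$ are at most $-2d^2-2d'^2+O(1+d+d')$, uniformly in $m$.

By (F2), only a finite set of strata contributes, and this set is independent of $m$. On a quasi-compact open substack, $R\Gamma$ commutes with filtered colimits. Take the limit over such substacks. ∎

## 6. The expansion

Fix a line bundle $\Lambda_1$, disjoint reduced divisors $P_1,\dots,P_{k-1}$, and an effective divisor $D_0$. Unless stated otherwise, $D_0=0$. Put $P_k=0$ and $\Lambda_{i+1}=\Lambda_i(-P_i)$.

Let $\mathcal H_i$ be the stack of pairs $E_i'\subset E_i$ with $E_i\in\mathcal B_{\Lambda_i}$ and $E_i/E_i'\cong\mathcal O_{P_i}$. On $\prod_{i=1}^k\mathcal H_i$, let $\mathcal K^i$ be the pullback of $\mathcal K$ by $(E_i',E_{i+1})$, and let $\mathcal F=A(E_1)_{D_0}\otimes\bigotimes_i\mathcal L(E_i)$. Define
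$$\mathcal V=R\Gamma\Big(\mathcal F\otimes\bigotimes_{i<k}\mathcal K^i\Big),\qquad \mathcal C=R\Gamma\Big(\mathcal F\otimes\bigotimes_{i<k}\operatorname{cone}(\mathcal O\to\mathcal K^i)\Big).$$
Thus $\mathcal V$ is the cohomology of $\mathcal F$ on the stack of chains $E_1\supset\dots\supset E_k$.

Given weights $0\le r_j\le k$, we use the following data:
$$S_i=\sum_{r_j>k-i}p_j,\qquad\Lambda_i=\mathcal O(-S_i),\qquad P_i=S_{i+1}-S_i\quad(i<k).$$
Modifying $E$ along the $S_i$ exhibits $\mathcal M_{C,p}$ as an iterated $\mathbb P^1$-bundle over the stack of chains, and $\bigotimes\mathcal L(E_i)=\mathcal L(r,k)$. By (F1), $\mathcal V=V(r,k)$.

Write $V_{[a,b]}=H^0(\bigotimes_{i=a}^b\mathcal L(E_i))$. By (F1) and the Künneth formula, $\mathcal C$ is the bar-type complex
$$\cdots\to\bigoplus_{i<j}V_{[1,i]}\otimes V_{[i+1,j]}\otimes V_{[j+1,k]}\to\bigoplus_iV_{[1,i]}\otimes V_{[i+1,k]}\to V(r,k),\tag{3}$$
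with last term in degree zero.

For $\mathbf m=(m_1,\dots,m_{k-1})$, let $(D_i)$ range over $C_{\mathbf m}=\prod C_{m_i}$. Put $m_0=\deg D_0$, $m_k=0$ and $D_k=0$. Define
$$\mathcal G_{\mathbf m}=\bigotimes_{i=1}^k\mathbb V_{\Lambda_i}(D_{i-1}+D_i)^\vee\otimes\bigotimes_{i=1}^{k-1}\big(W_{m_i}(\Lambda_i)\otimes\delta^{-2}\big),\qquad \mathcal T_{\mathbf m}=R\Gamma(C_{\mathbf m},\mathcal G_{\mathbf m})^\vee.$$
Since $\mathcal G_{\mathbf m}$ is a vector bundle, $\mathcal T_{\mathbf m}\in D^{\le0}$. It is zero unless
$$m_{i-1}+m_i\equiv\deg\Lambda_i\pmod2\quad\text{for all }i.\tag{4}$$

**Proposition 7.** *The complex $\mathcal V$ has an exhaustive increasing filtration, indexed by $\sum m_i$, whose graded pieces are the $\mathcal T_{\mathbf m}$ with all $m_i\ge0$. The same holds for $\mathcal C$, with all $m_i\ge1$. Replacing a factor $\mathcal K^i$ by $F_a$ imposes the condition $m_i\le a$.*

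*Proof.* Apply Lemma 6 to one factor $\mathcal K^i$ at a time. We check that the complexes on its two sides, pushed forward to $\mathcal B_{\Lambda_{i+1}}$, are tame. They are built from proper direct images of tensor products of bundles $\mathcal L(E_j)$, bundles $A_m(E_j)$ or $A_m(E'_j)$, and perfect complexes on symmetric powers of $C$. Weights of a proper direct image are bounded by the weights at the fixed points. At a fixed point, $A_m$ has weights at most $md$, and $\mathcal L(E_j)$ has weight $-2d^2+O(d)$. So the complexes are tame.

The graded pieces are therefore obtained by replacing $\mathcal K^i$ by $\mathcal K_{m_i}$. By Serre duality and (1), the latter is
$$R\Gamma\big(C_{m_i},\ \omega[m_i]\otimes\delta^2\otimes W_{m_i}(\Lambda_{i+1})^{-1}\otimes A_{m_i}(E_i')\otimes A_{m_i}(E_{i+1})\big).$$
Push forward along $\mathcal H_i\to\mathcal B_{\Lambda_i}$. By Lemma 2(a), this replaces $W_{m_i}(\Lambda_{i+1})^{-1}\otimes A_{m_i}(E_i')$ by $W_{m_i}(\Lambda_i)^{-1}\otimes A_{m_i}(E_i)$. Now apply Lemma 3 to each $E_i$, and then Serre duality. ∎

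Put $T_i=D_{i-1}+D_{i+1}+P_i$. When only $D_i$ varies, Lemma 4 shows that $\mathcal G_{\mathbf m}$ is a summand of a sum of bundles $A_{m_i}(\zeta)$ with $\zeta^2=K(T_i)$.

Call $i$ **concave** if $2m_i>\deg T_i$. If $T_i$ is not exceptional, Serre duality gives $h^1(\zeta)=0$, and so $h^0(\zeta)=\frac12\deg T_i$. By (1) we conclude:

> **(∗)** If $i$ is concave and $T_i$ is not exceptional, then $\mathcal G_{\mathbf m}$ has no cohomology along $C_{m_i}$.

**Proposition 8.** *Let $D_0=0$, and let $i_1<\dots<i_s$ be pairwise nonadjacent concave indices. Put $N_l=m_{i_l+1}$ if $l>1$ and $i_l=i_{l-1}+2$. Put $N_l=m_{i_l-1}+m_{i_l+1}$ otherwise. Then*
$$\mathcal T_{\mathbf m}\in D^{\le-c},\qquad c=\sum_l\lceil N_l/2\rceil.$$

*Proof.* Let $f:C_{\mathbf m}\to Y$ forget the divisors $D_{i_l}$. On each fibre of $f$, the bundle $\mathcal G_{\mathbf m}$ is an external tensor product. By (∗), $Rf_*\mathcal G_{\mathbf m}$ is supported on the locus $Z\subset Y$ where all the $T_{i_l}$ are exceptional.

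The divisor $T_{i_l}$ involves $N_l$ points that do not occur in the earlier $T_{i_j}$. Applying Lemma 1 successively gives $\operatorname{codim}Z\ge c$.

Locally, $Rf_*\mathcal G_{\mathbf m}$ is a complex of vector bundles in nonnegative degrees, so its dual lies in $D^{\le0}$. Therefore
$$\mathcal T_{\mathbf m}=R\Gamma\big(Y,(Rf_*\mathcal G_{\mathbf m})^\vee\otimes\omega_Y\big)[\dim Y]\in D^{\le\dim Z-\dim Y}.\qquad∎$$

## 7. Proof of Theorem C

After tensoring by a line bundle, we may assume $\Lambda=\mathcal O(-p_1)$. Take $n=1$ and $r=k=2a$. The spaces $V(j,j)$ vanish for odd $j$. So (3) is the degree $a$ part of the bar complex of $R=R(2,2)$, and
$$H^{1-j}(\mathcal C)=\operatorname{Tor}^R_j(\mathbb C,\mathbb C)_a.$$
By Proposition 7, it suffices to show that $\mathcal T_{\mathbf m}\in D^{\le1-a}$ whenever $m_1,\dots,m_{k-1}\ge1$.

By (4) we may assume $m_i\equiv i\pmod 2$, so consecutive terms of $m_0,\dots,m_k$ differ. Let $i_1<\dots<i_s$ be all the local maxima. They are concave and nonadjacent. Put $c_l=\sum_{j\le l}\lceil N_j/2\rceil$. We claim that
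$$2c_l\ge i_l-1+m_{i_l+1}.\tag{5}$$

For $l=1$ this follows from $m_{i_1-1}\ge i_1-1$. For the inductive step write $i=i_{l-1}$ and $i'=i_l$.

* Suppose $i'\ge i+3$, and let $v$ be the local minimum between $i$ and $i'$. Since $m_v\ge1$, we have $m_{i+1}\ge v-i$ and $m_{i'-1}\ge i'-v$. Adding $N_l=m_{i'-1}+m_{i'+1}$ to the previous inequality gives (5).
* Suppose $i'=i+2$. Then $2c_l\ge i-1+m_{i+1}+m_{i'+1}\ge i'-2+m_{i'+1}$. The last number is odd, so (5) follows.

Finally, $m_{i_s+1}\ge k-i_s-1$, so $2c_s\ge k-2$. Proposition 8 gives $\mathcal T_{\mathbf m}\in D^{\le1-a}$. ∎

## 8. Proof of Theorem A

We first extract a spanning set from §6. Let $D_1,\dots,D_{k-1}$ be reduced divisors, and take sections
$$f_i\in H^0\big(\mathcal H_i,\mathcal L(E_i)\otimes A(E_i)_{D_{i-1}}\otimes A(E_i')_{D_i}\big).$$
Multiply them on the stack of chains, and contract at the points of $D_1,\dots,D_{k-1}$ using the determinant. This gives an element of $H^0(\mathcal V)$.

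By Proposition 5, the classes of these elements in $H^0(\mathcal T_{\mathbf m})=H^0(\mathcal G_{\mathbf m})^\vee$ span the functionals given by evaluation at $(D_i)$. All the $\mathcal T_{\mathbf m}$ lie in $D^{\le0}$, so induction on the filtration gives:

> **(∗∗)** For each $\mathbf m$, choose a set of tuples of reduced divisors on which no nonzero section of $\mathcal G_{\mathbf m}$ vanishes identically. Then the corresponding contractions span $H^0(\mathcal V)$.

Call a section of $\mathcal L(r,k)\otimes A(E)_{D_0}$ **twisted**. We need twisted sections in §9.

**Lemma 9.** *Let $r\in\{0,1,2\}^n$ and $T=\sum_{r_j=1}p_j$, and let $D_0$ be disjoint from the marked points. Suppose that no square root of $K(D_0-T)$ has a nonzero section. Then $H^0(\mathcal L(r,2)\otimes A(E)_{D_0})$ is spanned by products of a twisted and an untwisted section of level one.*

*Proof.* Here $k=2$ and $P_1=T$. If $\zeta^2=K(D_0+T)$, the hypothesis says that $H^0(\zeta)\to\zeta|_T$ is injective. So is its $m$-th exterior power. By Lemma 4, we may use the divisors $D\le T$ in (∗∗).

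For such $D$, Lemma 2(a) shows that $f_1$ comes from $A(E_1(-T))_D$. For $x\in D$, the image of $E_1(-T)_x\to E'_{1,x}$ is a line isomorphic to $Q_x$. So the contraction is the product of a section of $\mathcal L(E_1)\otimes A(E)_{D_0}\otimes\bigotimes_{x\in D}Q_x$ and a section of $\mathcal L(E_2)\otimes\bigotimes_{x\in D}Q_x^{-1}$. ∎

With $D_0=0$, this is the second assertion of Theorem A. For the first, define a **network** to consist of:

* a multigraph without loops on $k$ vertices;
* distinct unmarked points $x_e\in C$, one for each edge $e$;
* for each vertex $v$, a section $f_v$ of $\mathcal L\otimes\bigotimes_{j\in S_v}Q_j\otimes\bigotimes_{e\ni v}E_{x_e}$, where $S_v\subset\{1,\dots,n\}$.

Its **value** is obtained by multiplying the $f_v$ and contracting along the edges.

Call the network **general** if every reduced divisor $T$ made of marked points and at least one edge point is non-exceptional. By Lemma 1 with $N=1$, this is a dense open condition on the edge points. It is preserved when edge points are discarded. By (∗∗), the values of general networks span $V(r,k)$.

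Suppose a general network has a component with at least three vertices. Choose adjacent vertices $u,v$ in that component, and contract $f_uf_v$ along all the edges joining $u$ to $v$. Regard the points of the other edges at $u$ or $v$ as additional marked points of weight one, using $E_x=H^0(\mathbb P(E_x),Q)$.

We obtain a section of level two. Its divisor of weight-one points contains an edge point, so it is not exceptional. By Lemma 9, the section is a sum of products of level-one sections. Hence the value of the network is a sum of values of general networks with fewer edges.

By induction, $V(r,k)$ is spanned by values of networks whose components have at most two vertices. These are products of sections of levels 1 and 2. ∎

## 9. Proof of Theorem B

Let $n=1$, $q=p_1$ and $B=\operatorname{Cox}(C,q)$. The ring for $n=0$ is the weight-zero part of $B$, so it suffices to treat $B$. Let $Z\subset C_2$ be the locus of exceptional divisors. By Lemma 1, $\dim Z\le1$.

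**Lemma 10.** *Every one-dimensional component of $Z$ contains a divisor $D$ such that the $B$-module $\bigoplus_{k\ge1,\ 0\le r\le k}H^0(\mathcal L(r,k)\otimes A(E)_D)$ is generated in levels at most 2.*

*Proof.* Suppose first that the general member $D=y_1+y_2$ is reduced. By Lemma 1 with $N=1$, neither point is constant on the component. So we may assume that $y_i\neq q$ and that $y_i+q$ is not exceptional.

Apply Theorem A to $(C;y_1,y_2,q)$, and consider a monomial in the generators with weight one at $y_1$ and at $y_2$. A level-two factor that involves one of these points must involve both. So the factors involving them have total level at most 2. The other factors lie in $B$.

Otherwise the component consists of the divisors $D=2y$. Repeat the network argument with one vertex twisted by $A(E)_{2y}$. To apply Lemma 9, we require in addition that no square root of $K(2y-T)$ has a section, for each $T$ in the definition of a general network.

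These square roots are the bundles $\eta(y)$ with $\eta^2=K(-T)$. If $T\ne0$ is not exceptional, then $h^0(\eta)=0<h^1(\eta)$. Hence $h^0(\eta(y))=0$ for all but finitely many $y$. So the extra condition is dense and open in $(y,(x_e))$. For very general $y$, it is therefore dense and open in $(x_e)$, for every number of edges. The network argument now applies unchanged. ∎

Fix $k\ge5$ and an even $r$ with $0\le r\le k$. Let $\widetilde B$ be the commutative algebra on the generators $V(0,1)$, $V(0,2)$, $V(2,2)$, subject to all the relations of $B$ of level less than $k$. Let $J$ be the kernel of $\widetilde B\to B$ in degree $(r,k)$. We must show that $J=0$.

Multiplication maps the term $\mathcal C^{-1}$ of (3) onto $\widetilde B_{(r,k)}$, because any monomial can be ordered with its factors from $V(2,2)$ last. This map kills boundaries. So it induces a surjection
$$H^{-1}(\mathcal C)\to J.$$

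Put $b=k-r$. If $b=0$, then $H^{-1}(\mathcal C)=0$ by §7. So let $b\ge1$, and let $\mathbf m$ be a positive vector satisfying (4). Then $m_i$ is even for $i\le b$, and $m_i\ne m_{i-1}$ for $i>b$. Only $P_b$ can be nonzero, and its degree is at most one.

Let $i\ge1$ be the least index with $m_i\ge m_{i+1}$. It is concave: we have $m_{i-1}<m_i$, and if $i=b$ the difference is at least 2. If $i\ge2$, then $m_{i-1}+m_{i+1}\ge3$, because $m_{i-1}\ge i$ and $m_3\ge1$. Proposition 8 therefore gives
$$\mathcal T_{\mathbf m}\in D^{\le-2}\quad\text{unless } i=1\text{ and }m_2\le2.\tag{6}$$

**The case $b\le2$.** Suppose $i=1$ and $m_2\le2$. The sequence $m_2,\dots,m_k$ has no equal neighbours. It is not strictly decreasing, since $m_2<k-2$. So it has a strict local maximum $i'\ge3$, which is concave. For the indices $1,i'$, both $N_1$ and $N_2$ are positive. By Proposition 8, $\mathcal T_{\mathbf m}\in D^{\le-2}$ in this case too. Hence $H^{-1}(\mathcal C)=0$ and $J=0$.

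**The case $b\ge3$.** Let $\mathcal C'$ be obtained from $\mathcal C$ by replacing $\mathcal K^2$ by $F_2$. By (6), the map $H^{-1}(\mathcal C')\to H^{-1}(\mathcal C)$ is surjective. The value $m_2=1$ is excluded by parity, so
$$\mathcal C'=R\Gamma(C_2,\mathcal Z\otimes\mathcal R)[2].$$
Here $\mathcal R$ and $\mathcal Z$ are perfect complexes on $C_2$ with the following fibres at $D$.

* For $\mathcal R$, it is the complex $\mathcal C$ of the last $k-2$ factors, with $D_0=D$.
* For $\mathcal Z$, up to a line, it is the complex $\mathcal C$ of the first two factors, read in reverse order, with $D_0=D$.

Both lie in $D^{\le0}$ by Proposition 7. By (∗), $\mathcal Z$ is supported on $Z$, since $m_1\ge2$ and $\deg D=2$.

For $v=(r',k')$ with $k'\ge1$ and $0\le r'\le k'$, put
$$\mathcal U_v=R\Gamma(\mathcal M_{C,q},\mathcal L(v)\otimes A_2(E)),\qquad \mathsf N_v=H^1(C_2,\mathcal Z\otimes\mathcal U_v).$$
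By Proposition 7, $\mathcal U_v\in D^{\le0}$; when $r'=k'$, apply Lemma 2(a) first. Since $\dim Z\le1$, the group $\mathsf N_v$ is $H^1$ of the degree-zero cohomology sheaf of $\mathcal Z\otimes\mathcal U_v$.

A map of sheaves supported on $Z$ is surjective on $H^1$ as soon as its cokernel has finite support. So Lemma 10 and Nakayama's lemma show that the $B$-module $\bigoplus_v\mathsf N_v$ is generated in levels at most 2.

Let $w=(r,k-2)$. The natural map $\mathcal U_w\to\mathcal R$ is surjective on degree-zero cohomology sheaves. Hence $\mathsf N_w\to H^{-1}(\mathcal C')\to J$ is surjective.

To see that this map is zero, put $e=(0,1)$. For every $v$, the same construction maps $\mathsf N_v$ to the middle cohomology of
$$V(e)\otimes V(e)\otimes V(v)\to\big(V(e)\otimes V(v+e)\big)\oplus\big(V(2e)\otimes V(v)\big)\to V(v+2e).$$
These maps are $B$-linear, with $B$ acting on the last tensor factors. Since $k-2\ge3$, the space $\mathsf N_w$ is spanned by multiples of elements of lower level. So its image in $J$ is spanned by multiples of relations of level less than $k$. These vanish in $\widetilde B$. Thus $J=0$.

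**Consequences.** Statement (1) of the theorem now follows from Beauville's result quoted in §1.

For (2) we prove more: *the even-level subring $B^{\mathrm{ev}}$ is generated by its level-two part, with quadratic relations.* Write $B=S/I$, where $S=\operatorname{Sym}(B_1\oplus B_2)$ and subscripts denote levels. The ring $S^{\mathrm{ev}}$ is a polynomial ring over the second Veronese subring of $\operatorname{Sym}B_1$, so it is quadratic. The ideal $I^{\mathrm{ev}}$ is generated by $I_2$ and $I_4$, because $I_3S^{\mathrm{odd}}=I_3S_1S^{\mathrm{ev}}\subset I_4S^{\mathrm{ev}}$. Taking the weight-zero part gives (2). ∎

## 10. Proof of Theorem D

We combine Theorem B with Manon's degenerations, letting only the marked points degenerate. We may assume that no weight exceeds the level. Let $\kappa=3$ in case (1) and $\kappa=2$ in case (2). Give $B^{\mathrm{ev}}$ the bigrading $B^{\mathrm{ev}}_{(a,c)}=V(2c,2a+2c)$.

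**Step 1: degeneration.** Suppose $n\ge2$. Choose a trivalent tree with $n$ marked leaves and one root leaf. In case (1), arrange the leaves of odd weight in pairs that share a vertex. In case (2), take a caterpillar with the root at one end.

Attach the corresponding tree of projective lines to $C$ at a point $q$, using the root. The resulting stable curve is a limit of pointed curves $(C,p)$ with $C$ fixed.

By [M2, Propositions 1.6 and 1.7], the Cox rings form a flat family over $\overline{\mathcal M}_{g,n}$. The fibre at a nodal curve degenerates flatly to the subring of the tensor product of the Cox rings of its components in which levels and weights agree at the nodes. The Cox ring of a three-pointed line is a semigroup algebra. So our ring degenerates to
$$R_0=\bigoplus_{w\in\Sigma}B^{\mathrm{ev}}_{\phi(w)}.$$
An element of degree $N$ of the semigroup $\Sigma$ is a nonnegative integer weighting of the edges of the tree such that:

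* the marked leaves carry $N$ times the prescribed weights;
* at each internal vertex the three weights satisfy the triangle inequalities and have even sum at most $4N\ell$.

The root weight is then an even number $2c$, and $\phi(w)=(N\ell-c,c)$. If $n\le1$, our ring is already of the form $R_0$, with $\Sigma=\mathbb N$.

**Step 2: the semigroup.** Attach a loop to the root. By [M1, Theorems 1.9 and 1.10], the semigroup of weightings of this genus-one graph is generated in degree one, with relations of degree at most $\kappa$. The weightings in which the loop has half the root weight form a face isomorphic to $\Sigma$. Every factorization of an element of a face lies in that face. So $\Sigma$ satisfies the same bounds.

**Step 3: the ring $R_0$.** All multiplication maps between bigraded pieces of $B^{\mathrm{ev}}$ are surjective. Hence $R_0$ is generated in degree one.

Let $R'$ have the same generators as $R_0$ and only its relations of degree at most $\kappa$. Let $w=w_1+\dots+w_N$ be a factorization into elements of degree one. The kernel of
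$$B^{\mathrm{ev}}_{\phi(w_1)}\otimes\dots\otimes B^{\mathrm{ev}}_{\phi(w_N)}\to B^{\mathrm{ev}}_{\phi(w)}$$
is spanned by exchanges of two generators and by quadratic relations of $B^{\mathrm{ev}}$. Each of these involves at most two tensor factors, so it holds in $R'$. The image of this tensor product in $R'_w$ therefore maps isomorphically to $B^{\mathrm{ev}}_{\phi(w)}$.

Two factorizations that differ in at most $\kappa$ terms have the same image, since $R'=R_0$ in degrees at most $\kappa$. By Step 2, such moves connect all factorizations of $w$. Thus $R'=R_0$. This completes the proof for $n\le1$.

**Step 4: general points.** The graded pieces of $\operatorname{Tor}_1(\mathbb C,\mathbb C)$ and $\operatorname{Tor}_2(\mathbb C,\mathbb C)$ are upper semicontinuous in flat families. So the bounds hold at the generic point of $C^n$.

By Theorem A and Nakayama's lemma, the sheaf of Cox rings over the configuration space of $C$ is finitely generated. So is the subalgebra formed by our rings, since it is the ring of invariants of a diagonalizable group. The presentation at the generic point therefore extends to a dense open set. ∎
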